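\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\title[Graded Lie Algebras and Representation Growth]
 {Filtered Pro-$p$ Groups and the Growth of Their Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{E}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\providecommand{\calA}{\mathcal{A}}
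\providecommand{\calJ}{\mathcal{J}}
\providecommand{\calM}{\mathcal{M}}
\providecommand{\calT}{\mathcal{T}}
\providecommand{\frakg}{\mathfrak{g}}
\providecommand{\frakm}{\mathfrak{m}}
\providecommand{\frakn}{\mathfrak{n}}
\providecommand{\fsl}{\mathfrak{sl}}
\providecommand{\bbN}{\mathbb{N}}
\providecommand{\bbP}{\mathbb{P}}
\providecommand{\bbZ}{\mathbb{Z}}
\providecommand{\bbF}{\mathbb{F}}

\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
  We prove that a filtered pro-$p$ group has polynomial representation growth as soon as the
  graded subalgebras of its Lie algebra have abelianisations of size polynomial in their
  index. The proof does not use the orbit method and works for every prime.

  It follows that perfect analytic groups over complete local rings of any Krull dimension
  have polynomial representation growth. For $\SL_n$ over a regular ring of dimension $d$ the
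  degree of growth lies between $2^d-2$ and an absolute multiple of $4^d$. We also extend the
  theorem of Lubotzky and Martin on $\SL_n(\bbZ)$, $n\geq 3$, to the profinite completions of
  elementary groups over all finitely generated commutative rings, and we bound the abscissae
  of zeta functions of boundary representations.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a profinite group and let $R_N(G)$ be the number of its continuous irreducible
complex representations of dimension at most $N$. The group has \emph{polynomial representation
growth} (PRG) if
\begin{equation*}
  \alpha(G) = \limsup_{N\to\infty} \frac{\log R_N(G)}{\log N}
\end{equation*}
is finite. For infinite $G$ this number is the abscissa of convergence of the representation
zeta function $\zeta_G(s) = \sum_\pi (\dim \pi)^{-s}$. Two basic problems of the subject are to
recognise the groups with PRG and to relate $\alpha(G)$ to the structure of $G$; see
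\cite{Kl2013, KiKl}.

So far PRG has been established family by family. Lubotzky and Martin \cite{LuMa04} proved it
for compact $p$-adic Lie groups with perfect Lie algebra and for arithmetic groups with the
congruence subgroup property. Jaikin-Zapirain treated standard groups over $\bbF_p[[t]]$; see
\cite[Thm.~3.2]{Garcia}. Bartholdi \cite{Bartholdi2017} dealt with self-similar branched groups
acting on rooted trees, and Klopsch, Piccolo and Sp\"ath \cite{KPS} characterised the
quasi-semisimple groups with PRG. The results on analytic groups concern rings of dimension one.
There, a representation of dimension $N$ factors through a principal congruence quotient of
order polynomial in $N$. This fails in higher dimension: the group
$\SL_n(\bbF_q[[t_1,\dots,t_d]])$ has representations of level $i$ and dimension $q^{O(i)}$,
whereas the logarithm of the order of its $i$-th congruence quotient grows like $i^d$.

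There is one well-known obstruction to PRG. If $H\leq G$ is open of index $N$, then inducing the
linear characters of $H$ gives
\begin{equation}\label{eq:obstruction}
  R_N(G) \geq |H:[H,H]|\,/\,N .
\end{equation}
Hence PRG forces the abelianisations of open subgroups to be polynomially bounded in the index;
for comparisons of the two growth functions see \cite{Jezernik, Sabatini}. Conversely, every
irreducible representation of a pro-$p$ group is induced from a linear character. But the
resulting upper bound involves the number of subgroups of index at most $N$, and this number is
polynomial only for $p$-adic analytic groups. Our main result removes this loss, provided the
obstruction is absent from a graded Lie algebra of $G$.

A \emph{filtration} of a pro-$p$ group $G$ is a chain $G = G_1 \supseteq G_2 \supseteq \dots$ of
open normal subgroups with trivial intersection such that $[G_i,G_j]\subseteq G_{i+j}$ and
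$G_i^p \subseteq G_{i+1}$. The commutator makes $L = \bigoplus_{i \geq 1} G_i/G_{i+1}$ a graded
Lie algebra over $\bbF_p$. Unless we say otherwise, dimensions and codimensions of subspaces are
taken over $\bbF_p$.

\begin{theorem}\label{thm:criterion}
  Let $G$ be a filtered pro-$p$ group with graded Lie algebra $L$. Assume that there are
  $b\geq 0$ and $c\geq 1$ such that
  \begin{equation}\label{eq:hypothesis}
    \codim\, [J,J] \leq b + c\,\codim J
  \end{equation}
  for every graded subalgebra $J\subseteq L$ of finite codimension. Then
  \begin{equation*}
    R_N(G) \leq p^{160\,bc}\, N^{1700\,c^2} \qquad \text{for all } N \in \bbN .
  \end{equation*}
  In particular, $G$ has polynomial representation growth.
\end{theorem}

The proof has two steps. To an irreducible character $\chi$ we attach a graded subalgebra
$S(\chi)\subseteq L$ of index $\chi(1)^2$, and we show that at most $|L:[J,J]|$ characters
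satisfy $S(\chi)\supseteq J$. There are in general too many subalgebras to sum over. So we then
construct polynomially many subspaces $J$, each of polynomial index, such that every subalgebra
of small index contains one of them.

Let $\Lambda$ be a commutative complete Noetherian local ring with maximal ideal $\frakm$ and
finite residue field $\bbF_q$. Following Lubotzky and Shalev \cite{LuSh94}, a $\Lambda$-standard
group has a filtration with graded Lie algebra
$\frakg\otimes_{\bbF_q}\bigoplus_{i\geq1}\frakm^i/\frakm^{i+1}$, where $\frakg$ is a finite
dimensional Lie algebra over $\bbF_q$. The group is called \emph{$\Lambda$-perfect} if
$\frakg = [\frakg,\frakg]$.

\begin{theorem}\label{thm:local}
  Let $\Lambda$ be as above, of Krull dimension $\dim\Lambda\geq 1$, and let
  $d = \dim_{\bbF_q}\frakm/\frakm^2$.
  \begin{enumerate}
  \item Every $\Lambda$-perfect group has polynomial representation growth.
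  \item For all $n\geq 3$ we have
    $2^{\dim\Lambda}-2 \leq \alpha(\SL_n(\Lambda)) \leq 250000\cdot 4^d$.
  \end{enumerate}
\end{theorem}

The bounds in (2) depend neither on $n$ nor on the characteristic. For
$\Lambda=\bbZ_p$ much smaller uniform bounds are due to Aizenbud and Avni \cite{AiAv16} and to
Budur \cite{Budur}. For $\dim \Lambda\geq 2$ we know of no earlier proof that
$\alpha(\SL_n(\Lambda))$ is finite. If $\Lambda$ is regular, then $d=\dim\Lambda$, and the
degree of growth is exponential in the dimension.

The constants in Theorem~\ref{thm:criterion} do not depend on $p$, and this allows us to pass
from local to global. For a commutative ring $A$, let $\EL_n(A)\leq\SL_n(A)$ be the subgroup
generated by the elementary matrices.

\begin{theorem}\label{thm:global}
  Let $A$ be a finitely generated commutative ring and let $n\geq 3$. The profinite completion
  of $\EL_n(A)$ has polynomial representation growth.
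\end{theorem}

By Suslin's theorem \cite{Suslin} this covers the universal lattices
$\SL_n(\bbZ[x_1,\dots,x_k])$ studied by Kassabov and Nikolov \cite{KaNi06}: they have only
polynomially many irreducible representations with finite image. For rings of $S$-integers the
statement is contained in \cite{LuMa04}. In general the congruence kernel can be infinite, and
we have to count projective representations of the local factors as well.

\subsection{Applications to representations on the boundary}

Let $G$ act continuously on a spherically symmetric rooted tree $\calT$, transitively on each
level. The locally constant functions on the boundary afford the representation
$\rho_\partial = \Ind_P^G(1)$, where $P$ is the stabiliser of a boundary point. Its zeta
function in the sense of Kionke and Klopsch \cite{KiKl} is
$\sum_\pi m(\pi,\rho_\partial)(\dim\pi)^{-s}$, where $m(\pi,\rho_\partial)$ is the multiplicity.
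Kionke \cite{Kionke} computed this series for locally $2$-transitive actions. His example is the
first congruence subgroup of $\GL_n$ over a discrete valuation ring, acting on the tree of
projective points, and there the abscissa of convergence is $0$. In higher dimension the
abscissa remains finite, but it is unbounded as the dimension grows.

\begin{corollary}\label{cor:boundary}
  In the situation of Theorem~\ref{thm:local}\,(2), let $\SL_n(\Lambda)$ act on the rooted tree
  whose $i$-th level is $\bbP^{n-1}(\Lambda/\frakm^i)$. The abscissa of convergence $\alpha_\partial$
  of the zeta function of $\rho_\partial$ satisfies
  \begin{equation*}
    \frac{2^{\dim\Lambda}-1}{n+1}-1 \leq \alpha_\partial \leq 250000\cdot 4^d+1 .
  \end{equation*}
\end{corollary}

The upper bound holds for every representation induced from a finite dimensional representation
of a closed subgroup. The finiteness of such abscissae was shown in \cite[Prop.~B]{KiKl} for
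compact $p$-adic Lie groups that are FAb relative to the subgroup.

\section{Preliminaries from linear algebra}\label{sec:linear}

In this section all vector spaces are finite dimensional over $\bbF_p$. The first lemma is a
variant, valid over small fields, of a theorem of Flanders \cite{Flanders}. Arguments of this
kind are used to compare the slice rank and the analytic rank of tensors \cite{AKZ, CoMo}, and
Lemma~\ref{lem:count} below is close in spirit to those comparisons.

\begin{lemma}\label{lem:halving}
  Let $\calM$ be a vector space of linear maps $E\to W$, and let $M_0\in\calM$ have maximal rank
  $\mu$.
  \begin{enumerate}
  \item For all $M\in\calM$ the induced map $\ker M_0\to W/\im M_0$ has rank at most $\mu/2$.
  \item There are subspaces $E'\subseteq E$ and $W'\subseteq W$ with $\dim E/E'\leq 2\mu$ and
    $\dim W'\leq 2\mu$ such that $M(E')\subseteq W'$ for all $M\in\calM$.
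  \end{enumerate}
\end{lemma}
\begin{proof}
  In suitable bases $M_0 = \left(\begin{smallmatrix} I&0\\0&0\end{smallmatrix}\right)$ and
  $M = \left(\begin{smallmatrix} A&B\\C&D\end{smallmatrix}\right)$, where $D$ is the induced
  map. Let $D_0$ be an invertible submatrix of $D$ of size $\rk D$, and let $B_0$, $C_0$ consist
  of the corresponding columns of $B$ and rows of $C$. Put $\Sigma = A-B_0D_0^{-1}C_0$. Then
  $M$ has a submatrix of rank $\rk D+\rk\Sigma$, and $M+M_0$ has one of rank
  $\rk D+\rk(\Sigma+I)$. Since $\rk\Sigma+\rk(\Sigma+I)\geq\mu$, we obtain
  $2\rk D+\mu\leq 2\mu$. This proves (1). Assertion (2) follows by induction on $\mu$, applied
  to the space of induced maps.
\end{proof}

\begin{lemma}\label{lem:progress}
  Let $\omega$ be an alternating form of rank $h$ on $V$ which vanishes on $S\times S$ for a
  subspace $S$. Then
  \begin{equation*}
    \dim \bigl(\rad\omega/(S\cap\rad\omega)\bigr) \leq \dim V/S - h/2 .
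  \end{equation*}
\end{lemma}
\begin{proof}
  The image of $S$ in the symplectic space $V/\rad\omega$ is isotropic, so $S+\rad\omega$ has
  codimension at least $h/2$. The left hand side is $\dim (S+\rad\omega)/S$.
\end{proof}

\begin{lemma}\label{lem:count}
  Let $F$ be a space of alternating forms on $V$ with $\dim F\leq n$, and let $K\geq 1$. Assume
  that for every subspace $U\subseteq V$ the forms in $F$ which vanish on $U\times U$ span a
  space of dimension at most $K\dim V/U$. Then for $h\geq 2$ the number of forms of rank $h$ in
  $F$ is at most $p^{17\sqrt{Khn}+4Kh}$.
\end{lemma}
\begin{proof}
  We may assume $n>2Kh$. For $E\subseteq F$ and $x\in V$ write
  $E^x = \{\eta\in E\mid \eta(x,\cdot)=0\}$. Fix $\omega\in F$ of rank $h$.

  \smallskip
  \emph{Step 1:} If $E\subseteq F$ is a subspace with $\dim E>2Kh$, then at least half of the
  vectors $x\in\rad\omega$ satisfy $\dim E^x\leq (1-\frac1{16K})\dim E$.\\
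  Consider the maps $E\to V^*$, $\eta\mapsto\eta(x,\cdot)$, for $x\in\rad\omega$. Let $\mu$ be
  their maximal rank, attained at $x_0$, and let $E'$, $W'$ be as in
  Lemma~\ref{lem:halving}\,(2). The forms in $E'$ vanish on $U\times U$, where $U$ is the
  common kernel of $W'$ in $\rad\omega$. Hence $\dim E-2\mu\leq K(h+2\mu)$, and so
  $\mu\geq\dim E/(8K)$. For every $x\in\rad\omega$, one of $x$ and $x_0-x$ gives a map of rank
  at least $\mu/2$. The claim follows.

  \smallskip
  \emph{Step 2:} Double counting.\\
  Put $g=\lceil 16K\ln(n/2Kh)\rceil$ and choose $x_1,\dots,x_g\in V$ independently and
  uniformly at random. Let $F^* = F^{x_1}\cap\dots\cap F^{x_g}$. We apply Step~1 to each $x_i$
  in turn. The event that $\omega\in F^*$ and $\dim F^*\leq 2Kh$ then has probability at least
  $(p^{-h}/2)^g\geq p^{-3hg/2}$. For fixed $x_1,\dots,x_g$ this event holds for at most
  $p^{2Kh}$ forms $\omega$. So there are at most $p^{3hg/2+2Kh}$ forms of rank $h$. As
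  $\ln z\leq\sqrt z$, we have $3hg/2\leq 3h/2+17\sqrt{Khn}$.
\end{proof}

\section{Characters and graded subalgebras}\label{sec:main}

\subsection{The subring attached to a character}

Here $G$ is a finite group with a chain of normal subgroups
$G=G_1\supseteq G_2\supseteq\dots$ which ends in $1$ and satisfies
$[G_i,G_j]\subseteq G_{i+j}$. We do not assume that the abelian groups $L_i=G_i/G_{i+1}$ have
prime exponent, so $L=\bigoplus_i L_i$ is a graded Lie ring. Our commutator is
$[u,v]=uvu^{-1}v^{-1}$.

Let $\pi$ be an irreducible unitary representation of $G$ on $V$, with character $\chi$. We equip
$\End(V)$ with the inner product $\tr(XY^*)$ and write $\calA_i\subseteq\End(V)$ for the algebra
spanned by $\pi(G_i)$. Define
\begin{equation*}
  S_i(\chi) = \{aG_{i+1}\in L_i \mid \pi(a)\in\calA_{i+1}\}
  \quad\text{ and }\quad S(\chi)=\bigoplus_i S_i(\chi).
\end{equation*}
Each $S_i(\chi)$ is a subgroup of $L_i$.

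\begin{lemma}\label{lem:index}
  A coset $aG_{i+1}\in L_i$ belongs to $S_i(\chi)$ if and only if $\chi$ does not vanish
  identically on it. Moreover, $|L:S(\chi)|=\chi(1)^2$.
\end{lemma}
\begin{proof}
  If $\chi$ vanishes on $aG_{i+1}$, then $\pi(a)\calA_{i+1}$ is orthogonal to $\calA_{i+1}$, so
  $\pi(a)\notin\calA_{i+1}$. Otherwise consider
  $\sum_{u\in aG_{i+1}}\overline{\chi(u)}\pi(u)$. The coset is stable under conjugation by $G$,
  so this operator is a scalar. Its trace is positive. Hence $1\in\pi(a)\calA_{i+1}$, and
  $\pi(a)\in\calA_{i+1}$.

  It follows that $\calA_i$ is the orthogonal sum of the spaces $\pi(a)\calA_{i+1}$, where $a$
  runs through representatives of $L_i/S_i(\chi)$. Thus
  $\dim\calA_i=|L_i:S_i(\chi)|\dim\calA_{i+1}$. Finally, $\calA_1=\End(V)$, and $\calA_i$
  consists of the scalars for large $i$.
\end{proof}

\begin{lemma}\label{lem:positive}
  Let $x\in S_i(\chi)$ and $y\in S_j(\chi)$. The average $m_\chi(x,y)$ of $\chi([u,v])/\chi(1)$
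  over all $u$ in the coset $x$ and all $v$ in the coset $y$ is a positive real number. In
  particular, $S(\chi)$ is a graded Lie subring of $L$.
\end{lemma}
\begin{proof}
  Averaging the conjugation action of $G_{i+1}$ on $\End(V)$ gives the orthogonal projection
  $\Pi$ onto the commutant of $\calA_{i+1}$. Write $x=aG_{i+1}$. The average of
  $\pi(u)X\pi(u)^{-1}$ over $u\in x$ is $\pi(a)\Pi(X)\pi(a)^{-1}$. This equals $\Pi(X)$, because
  $\pi(a)\in\calA_{i+1}$. So $m_\chi(x,y)$ does not change if we replace $x$ by the trivial
  coset $G_{i+1}$. In the same way, averaging $\pi(v)\pi(u)^{-1}\pi(v)^{-1}$ over $v$, we may
  replace $y$ by $G_{j+1}$. Therefore
  \begin{equation*}
    \chi(1)\,m_\chi(x,y)
    = \frac1{|G_{j+1}|}\sum_{v\in G_{j+1}}\tr\bigl(\Pi(\pi(v))\,\pi(v)^*\bigr)
    = \frac1{|G_{j+1}|}\sum_{v\in G_{j+1}}\Vert\Pi(\pi(v))\Vert^2 ,
  \end{equation*}
  and the term $v=1$ is positive. All the commutators $[u,v]$ lie in the coset
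  $[x,y]\in L_{i+j}$. Hence $\chi$ does not vanish on this coset, and $[x,y]\in S_{i+j}(\chi)$
  by Lemma~\ref{lem:index}.
\end{proof}

\begin{proposition}\label{prop:characters}
  Let $J\subseteq L$ be a graded subgroup. At most $|L:[J,J]|$ irreducible characters $\chi$ of
  $G$ satisfy $S(\chi)\supseteq J$.
\end{proposition}
\begin{proof}
  Let $\chi$ and $\chi'$ be two such characters, and put $\phi=\chi/\chi(1)$ and
  $\phi'=\chi'/\chi'(1)$. Suppose that $\phi=\phi'$ on $G_{k+1}$. Then there are irreducible
  constituents $\psi$ of $\chi|_{G_k}$ and $\psi'$ of $\chi'|_{G_k}$ whose restrictions to
  $G_{k+1}$ have a common constituent. So $\psi'$ occurs in
  \begin{equation*}
    \Ind_{G_{k+1}}^{G_k}(\psi|_{G_{k+1}})=\sum_\delta\delta\psi ,
  \end{equation*}
  where $\delta$ runs through the linear characters of $L_k$. Say $\psi'=\delta\psi$. By
  Clifford's theorem $\phi|_{G_k}$ is the average of the $G$-conjugates of $\psi/\psi(1)$, and
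  likewise for $\phi'$. Since $\delta$ is $G$-invariant, we obtain $\phi'=\delta\phi$ on $G_k$.

  Let $x\in J_i$ and $y\in J_j$ with $i+j=k$. Then
  $m_{\chi'}(x,y)=\delta([x,y])\,m_\chi(x,y)$. Both averages are positive by
  Lemma~\ref{lem:positive}, so $\delta([x,y])=1$. Thus $\delta$ is trivial on $[J,J]_k$.

  We conclude that, given $\phi|_{G_{k+1}}$, there are at most $|L_k:[J,J]_k|$ possibilities for
  $\phi|_{G_k}$. As $\phi$ determines $\chi$, the assertion follows by descending induction on
  $k$.
\end{proof}

\subsection{Approximating graded subalgebras}

Now let $L=\bigoplus_{k\geq1}L_k$ be a finite dimensional graded Lie algebra over $\bbF_p$ which
satisfies \eqref{eq:hypothesis}. For a graded subspace $T$ we put $\nu(T)=\codim\,[T,T]$. A
functional $\omega\in L_k^*$ is extended by zero to the other degrees. It defines the alternating
form $\omega^T(x,y)=\omega([x,y])$ on $T$, and the radical of this form is graded.

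\begin{lemma}\label{lem:subspaces}
  Every graded subspace $U\subseteq L$ satisfies $\nu(U)\leq b+2c\codim U$.
\end{lemma}
\begin{proof}
  Start with $J=L$. As long as some homogeneous functional $\omega$ vanishes on $[U,U]$ but not
  on $[J,J]$, replace $J$ by $\rad\omega^J$. By the Jacobi identity this is again a graded
  subalgebra. If $\omega^J$ has rank $h$, then the step raises $\codim J$ by $h$. By
  Lemma~\ref{lem:progress} it lowers $\dim J/(J\cap U)$ by at least $h/2$. So we end with a
  graded subalgebra $J$ such that $[J,J]\subseteq[U,U]$ and $\codim J\leq2\codim U$. Now apply
  \eqref{eq:hypothesis}.
\end{proof}

Put $K=4c$. We call a graded subspace $T$ \emph{tight} if
\begin{equation*}
  \nu(U)-\nu(T)\leq K\dim T/U\quad\text{ for all graded subspaces } U\subseteq T .
\end{equation*}
For every graded subspace $T$ we fix, once and for all, a graded subspace $T^\flat\subseteq T$
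which maximises $\nu(U)-K\codim U$ among the graded $U\subseteq T$. Then $T^\flat$ is tight and
\begin{equation}\label{eq:tightening}
  K\dim T/T^\flat\leq\nu(T^\flat)-\nu(T).
\end{equation}

\begin{lemma}\label{lem:tight}
  If $T$ is tight, then for every $k$ the space of forms $\{\omega^T\mid\omega\in L_k^*\}$
  satisfies the assumption of Lemma~\ref{lem:count}.
\end{lemma}
\begin{proof}
  Let $U\subseteq T$ be any subspace. The lowest homogeneous components of its elements span a
  graded subspace $U_0\subseteq T$ of the same dimension. Suppose that $x,y\in U$ have lowest
  components $x_i,y_j$ with $i+j=k$. Then $\omega([x,y])=\omega([x_i,y_j])$. So if $\omega^T$
  vanishes on $U\times U$, then $\omega$ vanishes on $[U_0,U_0]$. The space of these forms has
  dimension at most $\nu(U_0)-\nu(T)\leq K\dim T/U$.
\end{proof}

The next result is the core of the argument. Its proof explores a subalgebra degree by degree
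and charges the choices made to the size of what has been explored, as in Kesten's estimate for
the number of lattice animals \cite{Kesten}.

\begin{proposition}\label{prop:family}
  For every $r\geq0$ there is a family $\calJ$ of graded subspaces of $L$ with the following
  properties.
  \begin{enumerate}
  \item Every graded subalgebra of codimension at most $r$ contains a member of $\calJ$.
  \item Every $J\in\calJ$ satisfies $\codim J\leq2b+8cr$ and $\codim\,[J,J]\leq5bc+16c^2r$.
  \item $|\calJ|\leq p^{155bc+816c^2r}$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $S$ be a graded subalgebra of codimension at most $r$, and let $Y_k\subseteq L_k^*$ be the
  annihilator of $S_k$.

  \smallskip
  \emph{Step 1:} The construction.\\
  We start with $T=L^\flat$ and shrink $T$ in stages $k=1,2,\dots$, one for each degree of $L$.
  In stage $k$ we repeat the following \emph{move} as long as $\omega^T\neq0$ for some
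  $\omega\in Y_k$: choose $\omega\in Y_k$ such that $\omega^T$ has maximal rank, and replace $T$
  by $(\rad\omega^T)^\flat$. The space $T$ is always tight. By Lemma~\ref{lem:halving}\,(1), the
  rank of each move is at most half the rank of the preceding move in the same stage. Let $h_k$
  be the rank of the first move in stage $k$, and put $h_k=0$ if there is no move.

  From the end of stage $k$ onwards we have $[T,T]_k\subseteq S_k$. So the final space $T_\infty$
  yields a graded subspace $J=[T_\infty,T_\infty]$ of $S$. Let $\calJ$ be the family of all
  spaces $J$ obtained in this way. Then (1) holds.

  \smallskip
  \emph{Step 2:} The size of $J$.\\
  As $S$ is a subalgebra, the form $\omega^T$ vanishes on $S\cap T$ for all $\omega\in Y_k$. By
  Lemma~\ref{lem:progress}, a move of rank $h$ lowers $\dim T/(S\cap T)$ by at least $h/2$.
  Therefore the ranks of all moves add up to at most $2r$. In particular,
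  \begin{equation}\label{eq:sum-h}
    \sum_k h_k\leq2r .
  \end{equation}
  Let $\tau$ be the total codimension contributed by the operations $\flat$. The value $\nu(T)$
  never decreases, so \eqref{eq:tightening} and Lemma~\ref{lem:subspaces} give
  \begin{equation*}
    4c\,\tau\leq\nu(T_\infty)\leq b+2c\,(2r+\tau).
  \end{equation*}
  Hence $2c\tau\leq b+4cr$, and $\codim J=\nu(T_\infty)\leq2b+8cr$. Another application of
  Lemma~\ref{lem:subspaces} completes the proof of (2).

  \smallskip
  \emph{Step 3:} The choices in one stage.\\
  Let $T$ be the space at the beginning of stage $k$ and put $T'=[T,T]$. Let
  $N_k\subseteq L_k^*$ be the annihilator of $[T',T']_k$ and put $n_k=\dim N_k$. These data
  depend on $T$ and $k$, but not otherwise on $S$. We have $T'_i\subseteq S_i$ for all $i<k$,
  and so $[T',T']_k\subseteq[S,S]_k\subseteq S_k$. This means that
  \begin{equation*}
    Y_k\subseteq N_k .
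  \end{equation*}
  Since $J\subseteq T'$ in every stage, we also have
  \begin{equation}\label{eq:sum-n}
    \sum_k n_k\leq\codim\,[J,J]\leq5bc+16c^2r .
  \end{equation}

  The \emph{record} of stage $k$ is the sequence of forms used in its moves. Together with $T$
  it determines the space at the end of the stage. Each of these forms is induced by an element
  of $N_k$ on a tight space. By Lemmas~\ref{lem:count} and~\ref{lem:tight}, a move of rank $h$
  admits at most $p^{17\sqrt{Khn_k}+4Kh}$ choices.

  Fix the first rank $h_k$. There are at most $2^{h_k}$ possible sequences of ranks. In each of
  them the ranks sum to at most $2h_k$, and their square roots sum to at most
  $\sqrt{h_k}/(1-2^{-1/2})$. So the number of records with first rank $h_k$ is at most $p^e$,
  where
  \begin{equation*}
    e = 60\sqrt{Kh_kn_k}+8Kh_k+h_k\leq30n_k+39Kh_k .
  \end{equation*}

  \smallskip
  \emph{Step 4:} Counting.\\
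  Give a record of stage $k$ the weight $p^{-31n_k-40Kh_k}$. For fixed $T$ and $k$, the weights
  of all records which occur for some $S$ add up to at most $1$. Indeed, if $n_k=0$, then only
  the empty record occurs. If $n_k\geq1$, then the sum is at most
  $p^{-n_k}\sum_{j\geq0}p^{-2Kj}\leq\frac12\cdot\frac43$, because the ranks are even.

  Give a complete run of the construction the product of the weights of its records. By
  induction on the number of stages, the weights of all runs add up to at most $1$. By
  \eqref{eq:sum-h} and \eqref{eq:sum-n}, every run has weight at least
  $p^{-31(5bc+16c^2r)-320cr}$. A run determines $J$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
  Any finite set of irreducible representations factors through some $G/G_m$. Condition
  \eqref{eq:hypothesis} passes to graded quotients of $L$, as one sees by taking preimages of
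  subalgebras. So we may assume that $G$ is finite.

  Put $r=2\log_pN$. If $\chi(1)\leq N$, then $S(\chi)$ is a graded subalgebra of codimension at
  most $r$, by Lemmas~\ref{lem:index} and~\ref{lem:positive}. It therefore contains a member of
  the family $\calJ$ from Proposition~\ref{prop:family}. Proposition~\ref{prop:characters} now
  yields
  \begin{equation*}
    R_N(G)\leq\sum_{J\in\calJ}|L:[J,J]|\leq p^{160bc+832c^2r}=p^{160bc}N^{1664c^2}. \qedhere
  \end{equation*}
\end{proof}

\section{Groups over local rings}\label{sec:local}

Let $q=p^f$. We write $\frakn_d$ for the ideal $(t_1,\dots,t_d)$ of $\bbF_q[t_1,\dots,t_d]$,
graded by degree, and $e_1,\dots,e_d$ for the standard basis of $\bbZ^d$.

\subsection{Leading terms}

Suppose that the grading of $L$ is refined by a Lie grading $L=\bigoplus_{\alpha\in\bbZ^d}L^\alpha$,
where $L^\alpha$ has degree $|\alpha|=\sum_i\alpha_i$. We order these \emph{weights}
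lexicographically. For a graded subspace $J$, let $J^\alpha\subseteq L^\alpha$ consist of the
$\alpha$-components of those homogeneous elements of $J$ which have no component of larger
weight. Then
\begin{equation}\label{eq:leading}
  \codim J=\sum_\alpha\dim L^\alpha/J^\alpha\quad\text{ and }\quad
  [J^\alpha,J^\beta]\subseteq[J,J]^{\alpha+\beta}.
\end{equation}
For $L=\frakg\otimes_{\bbF_q}\frakn_d$ the weights are the non-zero elements of $\bbN_0^d$. We
identify $L^\alpha=\frakg t^\alpha$ with $\frakg$.

\begin{lemma}\label{lem:current}
  Let $\frakg$ be a finite dimensional Lie algebra over $\bbF_q$. Assume that, for some
  $\gamma\geq1$, all $\bbF_p$-subspaces $U,V\subseteq\frakg$ satisfy
  \begin{equation}\label{eq:gamma}
    \codim\,[U,V]\leq\gamma\,(\codim U+\codim V).
  \end{equation}
  Then $\frakg\otimes\frakn_d$ satisfies \eqref{eq:hypothesis} with
  $b=2^df\dim_{\bbF_q}\frakg$ and $c=2^{d+1}\gamma$.
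\end{lemma}
\begin{proof}
  The weights $\mu\in\{0,1\}^d$ contribute at most $b$ to $\codim\,[J,J]$. Every other weight is
  the sum of the two weights $\alpha=\lfloor\mu/2\rfloor$ and $\beta=\lceil\mu/2\rceil$, where we
  round each coordinate. By \eqref{eq:leading} it contributes at most
  $\gamma(\codim J^\alpha+\codim J^\beta)$. A given weight occurs at most $2^d$ times as $\alpha$
  and at most $2^d$ times as $\beta$.
\end{proof}

\begin{lemma}\label{lem:gamma}
  Inequality \eqref{eq:gamma} holds with $\gamma=\dim_{\bbF_q}\frakg$ if $\frakg\neq0$ is
  perfect. It holds with $\gamma=6$ if $\frakg=\fsl_n(\bbF_q)$ and $n\geq3$.
\end{lemma}
\begin{proof}
  Put $u=\codim U+\codim V$. Every $\bbF_p$-linear functional on $\frakg$ has the form
  $\Tr_{\bbF_q/\bbF_p}\circ\,\omega$ for a unique $\bbF_q$-linear $\omega$. If it vanishes on
  $[U,V]$, then the $\bbF_q$-bilinear form $\omega([x,y])$ has rank at most $u/f$.

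  Let $\frakg$ be perfect. If $u<f$, then this forces $\omega=0$. If $u\geq f$, then the claim is
  trivial.

  Now let $\frakg=\fsl_n(\bbF_q)$. We may assume $u<fn^2/6$. Write $\omega(x)=\tr(Mx)$ for a
  matrix $M$, which is determined up to adding scalar matrices. Let $k$ be the minimal rank of
  $M-\lambda$ for $\lambda\in\overline{\bbF}_q$. The centraliser of $M$ in the matrix algebra
  has dimension at most $n(n-k)$. So if $k\geq1$, the form $\omega([x,y])$ on $\fsl_n$ has rank
  at least $nk-2\geq nk/3$. Hence $k\leq3u/(fn)<n/2$. The minimising eigenvalue $\lambda$ is
  then unique, and so it lies in $\bbF_q$. Thus $\omega$ is represented by a matrix over
  $\bbF_q$ of rank at most $3u/(fn)$. There are at most $q^{2n\cdot3u/(fn)}=p^{6u}$ such
  matrices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
  The graded Lie algebra of a $\Lambda$-perfect group is a graded quotient of
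  $\frakg\otimes\frakn_d$ for a perfect $\frakg$. So (1) follows from
  Lemmas~\ref{lem:current} and~\ref{lem:gamma} and Theorem~\ref{thm:criterion}.

  Let $G=\SL_n(\Lambda)$ and let $G_i$ be the kernel of reduction modulo $\frakm^i$. These groups
  form a filtration of $G_1$, whose graded Lie algebra is a quotient of
  $\fsl_n(\bbF_q)\otimes\frakn_d$. It therefore satisfies \eqref{eq:hypothesis} with
  \begin{equation}\label{eq:constants}
    b=2^df(n^2-1)\quad\text{ and }\quad c=12\cdot2^d .
  \end{equation}
  By Frobenius reciprocity $R_N(G)\leq|G:G_1|\,R_N(G_1)$. Hence
  $\alpha(G)\leq1700\cdot144\cdot4^d$.

  For the lower bound let $\ell(i)$ be the length of $\Lambda/\frakm^i$. The index
  $N_i=|G:G_i|$ satisfies $\log_qN_i=(n^2-1)\ell(i)+O(1)$. The group $G_i/G_{2i}$ is abelian of
  order $q^{(n^2-1)(\ell(2i)-\ell(i))}$. By the Hilbert--Samuel theorem, $\ell(2i)/\ell(i)$
  tends to $2^{\dim\Lambda}$. Now \eqref{eq:obstruction} gives
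  $\alpha(G)\geq2^{\dim\Lambda}-2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boundary}]
  We keep the notation of the previous proof. An irreducible representation $\pi$ occurs in
  $\Ind_H^G(\sigma)$ at most $\dim\pi\cdot\dim\sigma$ times. So
  $\alpha_\partial\leq\alpha(G)+1$.

  Let $P$ be the stabiliser of the first coordinate line. The abelian group
  $G_i/(G_i\cap P)G_{2i}$ has at least $q^{(n-1)(\ell(2i)-\ell(i))}$ linear characters, and all
  of them occur in $\rho_\partial|_{G_i}$. A constituent of $\rho_\partial$ which contains one of
  them has dimension at most $N_i$. It therefore contains at most $N_i$ of them. Letting $i$
  tend to infinity we obtain the lower bound.
\end{proof}

\begin{example}
  Theorem~\ref{thm:criterion} also applies to groups of Cartan type. Let $p$ be odd, and let $G$
  be the group of continuous $\bbF_q$-automorphisms of $\bbF_q[[t_1,\dots,t_d]]$ which are
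  trivial modulo $\frakm^2$. For $d=1$ this is the Nottingham group. The congruence filtration
  has the Lie algebra $L$ spanned over $\bbF_q$ by the vector fields $t^a\partial_j$ with
  $|a|\geq2$. We give $t^a\partial_j$ the weight $a-e_j$.

  Given $t^w\partial_j$, write $w+e_j=a+a'$ with $a,a'\in\bbN_0^d$, where $|a'_i-a_i|\leq1$ for
  $i\neq j$ and $a'_j-a_j\in\{1,2\}$. Then
  \begin{equation*}
    [t^a\partial_j,t^{a'}\partial_j]=(a'_j-a_j)\,t^w\partial_j\neq0 ,
  \end{equation*}
  and both factors lie in $L$ for all but finitely many $w$. Each weight is used for a bounded
  number of pairs $(w,j)$, and the weight spaces have bounded dimension. At most $\codim J$
  weights satisfy $J^\alpha\neq L^\alpha$. So \eqref{eq:leading} implies
  \eqref{eq:hypothesis}, and $G$ has PRG for every $d$.
\end{example}

\section{Elementary groups over finitely generated rings}\label{sec:global}

To prove Theorem~\ref{thm:global} we need a bound for the central extensions of
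$\SL_n(\Lambda)$ which is uniform in the residue field.

\subsection{Cocycles}

A \emph{cocycle of degree $k$} on a graded Lie algebra $L$ is an alternating $\bbF_p$-bilinear
form $\omega\colon L\times L\to\bbF_p$ which vanishes on $L_i\times L_j$ for $i+j\neq k$ and
satisfies
\begin{equation}\label{eq:cocycle}
  \omega([x,y],z)+\omega([y,z],x)+\omega([z,x],y)=0 .
\end{equation}

\begin{lemma}\label{lem:cocycles}
  Let $\frakg$ be a perfect Lie algebra of dimension $g$ over $\bbF_q$, and let
  $J\subseteq L=\frakg\otimes\frakn_d$ be a graded subspace. The cocycles of degree at least $3$
  which vanish on $J\times J$ span a space of dimension at most $C(f+\codim J)$, where $C$
  depends only on $d$ and $g$.
\end{lemma}
\begin{proof}
  \emph{Step 1:} A cocycle $\omega$ of degree at least $3$ is the trace of an $\bbF_q$-bilinear
  form.\\
  For $\lambda\in\bbF_q$ define the symmetric form
  $D_\lambda(x,y)=\omega(\lambda x,y)-\omega(x,\lambda y)$, and put
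  $T_\lambda(x,y,z)=D_\lambda([x,y],z)$. Subtracting the identities \eqref{eq:cocycle} for
  $(\lambda x,y,z)$ and $(x,y,\lambda z)$ we find $T_\lambda(x,y,z)=T_\lambda(y,z,x)$. So
  scalars from $\bbF_q$ can be moved freely between the three arguments of $T_\lambda$. The
  identity $D_{\lambda\kappa}(x,y)=D_\lambda(\kappa x,y)+D_\kappa(x,\lambda y)$ then shows that
  \begin{equation*}
    T_{\lambda\kappa}(x,y,z)=T_\lambda(\kappa x,y,z)+T_\kappa(\lambda x,y,z).
  \end{equation*}
  Thus $\lambda\mapsto T_\lambda$ is a derivation of $\bbF_q$. It vanishes because
  $\lambda=\lambda^q$. Since $\frakg$ is perfect, $[L,L]$ contains all elements of degree at
  least $2$. Hence $D_\lambda=0$ for all $\lambda$, and the claim follows.

  \smallskip
  \emph{Step 2:} Cocycles of a single weight.\\
  Let $|\mu|\geq3$, and let $\omega$ be a cocycle of weight $\mu$, that is, $\omega$ vanishes on
  $L^\alpha\times L^\beta$ unless $\alpha+\beta=\mu$. Whenever $\alpha$ and $\mu-\alpha$ are
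  weights, put $B_\alpha(x,y)=\omega(xt^\alpha,yt^{\mu-\alpha})$ for $x,y\in\frakg$. By Step~1,
  the form $B_\alpha$ is zero or has rank at least $f$. Clearly $B_\alpha=0$ if and only if
  $B_{\mu-\alpha}=0$. Suppose that $\mu=\alpha_1+\alpha_2+\alpha_3$ is a sum of three weights.
  Since $\frakg$ is perfect, \eqref{eq:cocycle} shows that
  \begin{equation}\label{eq:two-of-three}
    B_{\alpha_1}=B_{\alpha_2}=0\quad\Longrightarrow\quad B_{\alpha_3}=B_{\alpha_1+\alpha_2}=0 .
  \end{equation}
  Let $I=\{i\mid\mu_i>0\}$. By \eqref{eq:two-of-three} and induction on $|\alpha|$, the cocycle
  $\omega$ is zero if $B_{e_i}=0$ for all $i\in I$. So the cocycles of weight $\mu$ form a space
  of dimension at most $dg^2f$.

  Call $\mu$ \emph{good} if $\alpha_0=\lfloor\mu/2\rfloor$ is non-zero and both $J^\alpha$ and
  $J^{\mu-\alpha}$ have codimension less than $f/2$ for $\alpha=\alpha_0$ and for all
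  $\alpha=\alpha_0+e_i$ with $i\in I$. Note that $\mu-\alpha$ is a weight for these $\alpha$,
  because $|\mu|\geq3$. Suppose that $\mu$ is good and that $B_\alpha$ vanishes on
  $J^\alpha\times J^{\mu-\alpha}$ for all $\alpha$. Then $B_{\alpha_0}$ and all
  $B_{\alpha_0+e_i}$ have rank less than $f$, so they are zero. We apply \eqref{eq:two-of-three}
  to $\mu=\alpha_0+(\mu-\alpha_0-e_i)+e_i$ and obtain $B_{e_i}=0$ for all $i\in I$. Hence
  $\omega=0$.

  \smallskip
  \emph{Step 3:} Conclusion.\\
  Every cocycle of degree $k$ is a sum of cocycles of single weights. If it vanishes on
  $J\times J$, then its non-zero component of smallest weight $\mu$ vanishes on all
  $J^\alpha\times J^{\mu-\alpha}$. By Step~2 this $\mu$ is not good. So the dimension in question
  is at most $dg^2f$ times the number of weights which are not good. At most $2\codim J/f$
  weights $\alpha$ satisfy $\codim J^\alpha\geq f/2$, and each of them spoils at most
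  $(2d+2)2^d$ weights $\mu$. In addition, at most $2^d$ weights $\mu$ have $\alpha_0=0$.
\end{proof}

\subsection{Central extensions}

\begin{proposition}\label{prop:extensions}
  Let $n\geq3$ and let $\Lambda$ be a commutative complete Noetherian local ring with residue
  field $\bbF_q$ and $\dim_{\bbF_q}\frakm/\frakm^2\leq d$. Let $E$ be a topologically perfect
  profinite central extension of $\SL_n(\Lambda)$.
  \begin{enumerate}
  \item $R_N(E)\leq(qN)^C$ for all $N$, where $C$ depends only on $n$ and $d$.
  \item Every non-trivial irreducible representation of $E$ has dimension at least $q^{1/4}$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Throughout, $C$ denotes constants which depend only on $n$ and $d$. Let $Z$ be the kernel of
  $E\to\SL_n(\Lambda)$. Every open normal subgroup of $E$ contains a normal subgroup whose
  quotient is a finite central extension of some $\SL_n(\Lambda/\frakm^i)$. So for (1) we may
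  assume that $\Lambda$ and $E$ are finite.

  Let $G_k$ and $L$ be as in the proof of Theorem~\ref{thm:local}, and let $P\leq E$ be the
  preimage of $G_1$. This is a nilpotent group. Put $Q=E/P=\SL_n(\bbF_q)$. Since
  $R_N(E)\leq|Q|\,R_N(P)$, it suffices to bound $R_N(P)$. Let $\widetilde L$ be the graded Lie
  ring of the lower central series $(P_k)$ of $P$. As $L$ is generated in degree one, the
  groups $G_k$ form the lower central series of $G_1$. Hence $\widetilde L_k$ maps onto $L_k$,
  and the kernel is the image of $Z\cap P_k$. In particular, the bracket of $\widetilde L$
  factors through $L\times L$, and $\widetilde L_k$ has exponent dividing $p$ for $k\geq2$.

  \smallskip
  \emph{Step 1:} The groups $\widetilde L_1$ and $\widetilde L_2$ have order at most $q^C$.\\
  The group $Q$ is generated by at most $n^2$ elements, namely the matrices $1+E_{ij}$ and one
  diagonal matrix. It acts on $\widetilde L_k$, and for $x\in Q$ the endomorphism $x-1$ factors
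  through $L_k$. Thus $|[\widetilde L_k,Q]|\leq|L_k|^{n^2}\leq q^C$ for $k\leq2$, and it remains
  to bound the coinvariants.

  For $k=1$ they are $P/[P,E]$. As $E$ is perfect, this is a quotient of the Schur multiplier of
  $Q$, which is trivial for all but finitely many pairs $(n,q)$ with $n\geq3$; see
  \cite{Steinberg}. For $k=2$ they are a quotient of the coinvariants of
  $L_1\otimes_{\bbF_p}L_1$, which are dual to $\Hom_{\bbF_p[Q]}(L_1,L_1^*)$. The
  $\bbF_p[Q]$-module $\fsl_n(\bbF_q)$ is generated by $E_{12}$. So $L_1$ is generated by $d$
  elements, and there are at most $|L_1|^d$ homomorphisms.

  \smallskip
  \emph{Step 2:} Proof of (1).\\
  Let $J\subseteq L$ be a graded subspace with preimage $\widetilde J\subseteq\widetilde L$. For
  $k\geq3$ the group $\widetilde L_k$ is spanned by brackets. A non-zero functional on
  $\widetilde L_k$ which vanishes on $[\widetilde J,\widetilde J]_k$ therefore gives a non-zero
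  cocycle of degree $k$ on $L$ which vanishes on $J\times J$. We pull these cocycles and $J$ back
  to $\fsl_n(\bbF_q)\otimes\frakn_d$. Lemma~\ref{lem:cocycles} and Step~1 yield
  \begin{equation}\label{eq:cover}
    |\widetilde L:[\widetilde J,\widetilde J]|\leq p^{C(f+\codim J)} .
  \end{equation}

  Let $\chi$ be an irreducible character of $P$ of degree at most $N$. The group $Z$ acts by
  scalars, so $S(\chi)$ contains the kernel of $\widetilde L\to L$. Hence $S(\chi)$ is the
  preimage of a graded subalgebra of $L$ of codimension at most $r=2\log_pN$. We apply
  Proposition~\ref{prop:family} to $L$ with the constants \eqref{eq:constants}. It provides at
  most $(qN)^C$ subspaces $J$, each of codimension at most $C(f+r)$, such that
  $S(\chi)\supseteq\widetilde J$ for one of them. Proposition~\ref{prop:characters} and
  \eqref{eq:cover} now give $R_N(P)\leq(qN)^C$.

  \smallskip
  \emph{Step 3:} Proof of (2).\\
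  The conjugates of $U=\{1+xE_{12}\mid x\in\Lambda\}$ generate $\SL_n(\Lambda)$. So the
  restriction to $U$ of a non-trivial representation contains a non-trivial additive character
  $\psi$. Conjugating with $\diag(u,1,u^{-1},1,\dots,1)$ we find the characters
  $x\mapsto\psi(ux)$ for all units $u$. These are distinct for units which differ modulo
  $\frakm$. As $\SL_n(\Lambda)$ is perfect, the dimension is at least
  $\max(2,q-1)\geq\sqrt q$. Finally, let $\pi$ be a non-trivial irreducible representation of
  the perfect group $E$. Then $\pi\otimes\overline\pi$ is a non-trivial representation of
  $\SL_n(\Lambda)$, and so $(\dim\pi)^2\geq\sqrt q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
  Suppose that $A$ is generated by $k$ elements, and let $\Gamma$ be the profinite completion of
  the perfect group $\EL_n(A)$. For a maximal ideal $\frakm$ of $A$, let $\Lambda_\frakm$ be the
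  $\frakm$-adic completion of $A$. Its residue field is finite, of order $q_\frakm$ say, and its
  maximal ideal is generated by $k+1$ elements. For every $q$ there are at most $q^k$ maximal
  ideals with $q_\frakm=q$.

  The congruence completion of $\EL_n(A)$ is $\prod_\frakm\SL_n(\Lambda_\frakm)$. Rapinchuk and
  Rapinchuk \cite{RaRa} proved, for every commutative Noetherian ring $A$ and $n\geq3$, that the
  kernel $Z$ of the map from $\Gamma$ onto the congruence completion is central. Let $E_\frakm$
  be the closed commutator subgroup of the preimage of $\SL_n(\Lambda_\frakm)$ in $\Gamma$. It is
  a topologically perfect central extension of $\SL_n(\Lambda_\frakm)$. By the three subgroups
  lemma, the groups $E_\frakm$ commute with each other. Together with $Z$ they generate $\Gamma$
  topologically. Since $\Gamma$ is topologically perfect, they do so without $Z$.

  Consequently every irreducible representation of $\Gamma$ is a tensor product of irreducible
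  representations of the groups $E_\frakm$, almost all of them trivial, and it is determined by
  these factors. For real $s$ this gives
  $\zeta_\Gamma(s)\leq\prod_\frakm\zeta_{E_\frakm}(s)$. By Proposition~\ref{prop:extensions}
  with $d=k+1$,
  \begin{equation*}
    \zeta_{E_\frakm}(s)-1\leq\sum_{N\geq\max(2,\,q_\frakm^{1/4})}N^{5C-s}.
  \end{equation*}
  If $s$ is large in terms of $C$ and $k$, then the right hand side is at most
  $q_\frakm^{-k-2}$ for all $\frakm$. Hence the product converges.
\end{proof}

\begin{remark}
  Theorem~\ref{thm:criterion} is a sufficient condition, and we prove no converse. Condition
  \eqref{eq:hypothesis} depends on the filtration. For an open subgroup $H$, the graded algebra
  of $[H,H]$ can be much larger than the derived algebra of the graded algebra of $H$. Our
  arguments therefore do not decide whether \eqref{eq:obstruction} is the only obstruction to
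  PRG among all pro-$p$ groups. They also leave open whether the exponent $c^2$ can be replaced
  by $c$. This would close the gap between $2^d$ and $4^d$ in Theorem~\ref{thm:local}.
\end{remark}

\end{document}
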